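# On the irregularity of non-abelian multiple planes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B\subset\mathbb P^2$ be an irreducible curve with simple singularities. We show that a subgroup of index $n$ in $\pi_1(\mathbb P^2\smallsetminus B)$ has first Betti number $O(n^2)$, and $O(n)$ if the subgroup is normal. The constants are absolute; in particular, they do not depend on $\deg B$. Both orders of growth are attained. For arbitrary singularities, the constants depend only on the maximal multiplicity.

## 1. Introduction

### 1.1. Motivation

Let $B\subset\mathbb P^2$ be a reduced complex curve of degree $d$, and let $\Pi=\pi_1(\mathbb P^2\smallsetminus B)$. A subgroup $\Pi'\subset\Pi$ of index $n$ defines a *multiple plane*, i.e., a normal $n$-fold covering of $\mathbb P^2$ unramified outside $B$. The existence and the irregularity of such coverings were O. Zariski's reasons for studying $\Pi$, see [Z1], [Z2].

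A. Degtyarev [D] conjectured that $\Pi$ is finite whenever $B$ is an irreducible sextic with simple singularities which is not of torus type. He verified this for the sextics admitting a dihedral quotient of order $10$. The conjecture implies that all multiple planes branched along such a sextic are regular; for cyclic coverings, this is the true part of an earlier conjecture of M. Oka.

In higher degrees the dichotomy breaks down, as all spherical braid groups appear [Z3]. One can still ask how far from finite $\Pi$ can be, as measured by the Betti numbers $b_1(\Pi')$.

The published bounds known to me grow with $d$. Schreier's formula gives $b_1(\Pi')\le(d-2)n+1$. For abelian coverings, the irregularity is a sum of superabundances of linear systems, see [L1], [Na], [L3]. For irreducible curves with nodes and cusps, the Alexander polynomial has degree at most $5d/3-2$ by [CL]; see [Kl] for another linear bound. How large this degree can be is asked in [L2] and [CL].

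In this paper we eliminate $d$ for all coverings at once and find the exact order of growth in $n$.

### 1.2. Principal results

Throughout, $m\ge2$ is an upper bound for the multiplicities of the points of $B$. For simple singularities one can take $m=3$.

**Theorem 1.1.** *Let $B$ be an irreducible plane curve of any degree, and let $\Pi'\subset\Pi$ be a subgroup of index $n$. Then:*

1. $b_1(\Pi')\le10^4m^2(n-1)^2$;
2. *if $\Pi'$ is normal, then $b_1(\Pi')\le Cm^6n$, where $C$ is an absolute constant.*

*Neither exponent of $n$ can be lowered, even for curves with nodes and cusps only.*

The same bounds hold for twice the irregularity of the corresponding multiple plane.

### 1.3. Other results and contents

Statement (1) follows from a bound for each representation separately, and this bound applies to reducible curves as well. Recall that an irreducible representation is *primitive* if it is not induced from a proper subgroup.

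**Theorem 1.2.** *Let $X$ be a resolution of a Galois covering of $\mathbb P^2$ unramified outside a reduced curve $B$. Let $V$ be a nontrivial irreducible representation of the Galois group, of dimension $r$, and let $b$ be its multiplicity in $H^1(X;\mathbb C)$. If $B$ is irreducible or $V$ is primitive, then*
$$r+b\le10^4m^2r^2.$$

In Section 2 we attach to $V$ a *degree* $\delta$ and a *class* $\delta^*$ and bound $r+b$ by $\delta^2/(\delta+\delta^*)$. It then remains to show that the class is large. To this end, we measure the overlap of the subspaces of $V$ moved by two colliding meridians. The total overlap is bounded from above in terms of $\delta+\delta^*$ in Section 3, and from below in Section 4. The theorems are proved in Section 5, and the examples are given in Section 6.

The use of the Hodge index theorem on a covering goes back to M. Nori [No] and Vik. Kulikov [Ku]. Inequality (2.5) below is similar in form to the parabolic Bogomolov inequality applied by D. Panov [P] to line arrangements. Formula (3.2) is a special case of known formulas for Hodge bundles of admissible coverings, cf. [Ch], [Zh]; a proof is included.

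The constants have not been optimized. We do not control torsion, and we do not settle the conjecture of [D] itself. I do not know whether $m$ can be removed from Theorem 1.1.

## 2. The construction

### 2.1. The reduction

Fix an epimorphism $\Pi\to G$ onto a finite group. Let $X_0\to\mathbb P^2$ be the corresponding normal covering, and let $X\to X_0$ be an equivariant resolution which is an isomorphism away from the points over $\operatorname{Sing}B$. Cohomology has complex coefficients.

Fix a nontrivial irreducible unitary representation $V$ of $G$ of dimension $r$. For a virtual $G$-module $A$, put $\langle A\rangle=\dim(A\otimes V)^G$. Since $H^1(X)$ is defined over $\mathbb Q$, the multiplicity of $V$ in $H^1(X)$ is $b=\langle H^1(X)\rangle$.

For $g\in G$, let $M_g=(g-1)V$ and $s(g)=\dim M_g$, and let $P_g$ be the orthogonal projector to $M_g$. Operators on $V$ are given the Hilbert–Schmidt norm $\|\cdot\|$.

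*We always assume that each meridian acts on $V$ nontrivially.* This is automatic if $B$ is irreducible. Otherwise, one can replace $G$ with its image and discard the superfluous components; this does not change $b$.

Let $D$ be a disk in a line, transversal to $B$, with geometric generators $\sigma_i$, and let $X_D$ be its preimage in $X$. Counting the Euler characteristic gives
$$\langle H^1(X_D)\rangle=\sum s(\sigma_i)-\dim\sum M_{\sigma_i}.\tag{2.1}$$

For $z\in\operatorname{Sing}B$, let $D_z$ be the intersection of a Milnor ball with a generic line passing close to $z$. Denote by $s_z$ and $r_z$ the two terms on the right of (2.1) for $D=D_z$. Put $b_z=\langle H^1(X_z)\rangle$, where $X_z$ is the fiber of $X$ over $z$. The meridians in $D_z$ generate the local fundamental group. Hence $H^1(X_z)$ embeds into $H^1(X_{D_z})$, and $b_z\le s_z-r_z$.

For a component $B'\subset B$, let $s(B')$ be the value of $s$ on its meridians, and let $d^*(B')$ be its class (zero for a line). Put
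$$\delta=\sum_{B'}s(B')\deg B',\qquad
\delta^*=\sum_{B'}s(B')\,d^*(B')+\sum_z(s_z-r_z-b_z)\ge0.$$

**Theorem 2.1.** *One has $(r+b)(\delta+\delta^*)\le\delta^2$.*

The proof is given in 2.4, after the necessary surfaces have been constructed.

### 2.2. The ruled surface

Blow up a generic point $O\in\mathbb P^2$. Pull the resulting ruling back along a finite covering $\Gamma\to\mathbb P^1$ such that $B$ splits into sections $B_1,\dots,B_d$ of the new ruled surface $S\to\Gamma$. After a further base change, we can assume that all local intersection indices of these sections are divisible by $|G|$.

Let $N=\deg(\Gamma/\mathbb P^1)$, and let $H$ be the pull-back of a line. Each $B_i$ is disjoint from the exceptional section, hence numerically equivalent to $H$. One has $H^2=N$.

Blow up the common points of the sections until their proper transforms $\tilde B_i\subset S'$ are disjoint. The points blown up, proper or infinitely near, are called *clusters*. For a cluster $p$, let $I_p$ be the set of sections through $p$; one has $2\le|I_p|\le m$. Then
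$$\text{each pair }i\ne j\text{ belongs to exactly $N$ sets }I_p,\qquad\tilde B_i^2=N-n_i,\tag{2.2}$$
where $n_i$ is the number of clusters $p$ with $i\in I_p$.

A cluster $p$ is a smooth point of its fiber. Take a small bidisk $U_p$ about $p$, with coordinates $(t,y)$, where $t$ is a parameter on $\Gamma$. Let $D_p\subset U_p$ be a disk $t=\mathrm{const}\ne0$.

Fix a sheet of the covering over $D_p$ and geometric generators $\sigma_i\in G$, $i\in I_p$. Their product $g_p$ represents $\partial D_p$. We abbreviate $P_i=P_{\sigma_i}$ and $s_i=s(\sigma_i)$. The number $s_i$ does not depend on $p$, and $\sum_{i=1}^ds_i=\delta$.

The local group $G_p\subset G$ is generated by the $\sigma_i$ and a meridian $\gamma$ of $\{t=0\}$. Since the sections are single-valued, $\gamma\sigma_i\gamma^{-1}$ is conjugate to $\sigma_i$ by a word in the $\sigma_j$, $j\in I_p$. Hence the space $M_p=\sum_{i\in I_p}M_{\sigma_i}$ is $G_p$-invariant.

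Put $s_p=\sum_{i\in I_p}s_i$ and $r_p=\dim M_p$. Let $b_p$ be the rank of the restriction map from $(H^1(X)\otimes V)^G$ to $H^1(X_{D_p})\otimes V$. By (2.1), one has $r_p+b_p\le s_p$.

We single out two kinds of clusters.

- Each simple tangent through $O$ to a component $B'$ gives $N/2$ *tangent* clusters. They have $s_p=2s(B')$, $r_p=s(B')$, and $b_p=0$.
- Each point $z\in\operatorname{Sing}B$ gives at least $N$ clusters containing all sections through $z$, because the line $Oz$ is transversal to the branches at $z$. They have $s_p=s_z$, $r_p=r_z$, and $b_p\le b_z$.

### 2.3. The covering surface

Let $X'\to S'$ be the normalized pull-back of $X_0$. It is connected, since the meridians in a generic line generate $\Pi$. Its branch locus has normal crossings, so its singularities are cyclic quotients.

Let $\tilde X$ be an equivariant resolution of $X'$ dominating $X$. All classes are pulled back to $\tilde X$, and *intersection numbers are divided by $|G|$*. We extend the intersection form to real $(1,1)$-classes $v$ with coefficients in a Euclidean space. The Hodge index theorem states that
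$$v^2\le|v\cdot H|^2/N.\tag{2.3}$$

Let $e_p$ be the total transform of the exceptional curve of $p$. According to the connected components of the preimage of $U_p$, it splits as $e_p=\sum_{c\in G/G_p}e_{p,c}$. The classes $e_{p,c}$ are orthogonal to each other and to $H$, and $e_{p,c}^2=-1/[G:G_p]$.

The pull-back of $\tilde B_i$ to $X'$ is a sum of disjoint curves $R$, each taken with its multiplicity. Each $R$ is fixed pointwise by the corresponding meridian $\sigma_R$. Let $\Omega_i$ be the $G$-conjugacy class of operators on $V$ formed by these meridians.

Given a collection $f=(f_1,\dots,f_d)$ of functions $f_i$ on $\Omega_i$, with values in a Euclidean space, put $[f]=\sum_i\sum_RR\otimes f_i(\sigma_R)$. Denoting by $\mathbf E$ the mean value, we have
$$\begin{gathered}
[f]\cdot H=N\sum_i\mathbf Ef_i,\qquad[f]^2=\sum_i(N-n_i)\,\mathbf E|f_i|^2,\\
[f]\cdot e_{p,c}=\frac1{|G|}\sum_{g\in c}\ \sum_{i\in I_p}f_i(g\sigma_ig^{-1}).
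\end{gathered}\tag{2.4}$$
The first two formulas hold because $G$ permutes the curves over $\tilde B_i$ transitively. The last one counts the points of these curves over $D_p$.

### 2.4. Proof of Theorem 2.1

Choose a basis of $(H^1(X)\otimes V)^G$ consisting of $V$-valued forms $\omega_1,\dots,\omega_b$, each holomorphic ($\epsilon_k=1$) or antiholomorphic ($\epsilon_k=-1$). In an orthonormal basis of $V$, put
$$\theta_{kl}=\sqrt{-1}\sum_\alpha\omega_k^\alpha\wedge\bar\omega_l^\alpha,\qquad
\Theta^{\alpha\beta}=\sqrt{-1}\sum_k\epsilon_k\,\omega_k^\alpha\wedge\bar\omega_k^\beta.$$
Thus $\Theta$ is an invariant $(1,1)$-class with coefficients in the space $\operatorname{Herm}V$ of Hermitian operators.

If $\epsilon_k\ne\epsilon_l$, then $\theta_{kl}$ or its conjugate is an invariant holomorphic $2$-form on $X$, hence zero. Normalize the basis so that $\theta_{kk}\cdot H=N\epsilon_k$ and $\theta_{kl}\cdot H=0$ for $k\ne l$.

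The matrix $A_p=(\epsilon_k\theta_{kl}\cdot e_p)$ is a positive combination of the Gram matrices of the forms $\omega_k$ restricted to the components of $e_p$. Hence it is positive semidefinite.

We claim that $\operatorname{rk}A_p\le b_p$. Let $\mathcal U$ be a connected component of the preimage of $U_p$ in $\tilde X$. Away from $\{t=0\}$, it is a fiber bundle over a punctured disk. A class in $H^1(\mathcal U)$ vanishing on the fiber therefore restricts to a multiple of $dt/t$. Integration around a component of $\{t=0\}$ shows that the multiple is zero, and so is the class. This proves the claim.

Reordering the four factors gives $\Theta^2=-\sum_{k,l}\theta_{kl}\cdot\bar\theta_{kl}$. The intersection form on $H^{1,1}$ is negative definite on the orthogonal complement of $H$ and the $e_p$. Hence
$$\Theta^2\ge-Nb+\sum_p\|A_p\|^2.$$

For $c=gG_p$, let $Q_{p,c}$ be the projector to $gM_p$. Given numbers $x_p\ge0$, put
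$$\Phi=[P]+\sum_px_p\sum_ce_{p,c}\otimes Q_{p,c},\qquad h=H\otimes\mathrm{id},$$
where $P$ stands for the function $\sigma\mapsto P_\sigma$. By (2.4),
$$\Phi^2=N\delta+\sum_p(2x_ps_p-s_p-x_p^2r_p),\qquad\Phi\cdot h=N\delta,\qquad\Theta\cdot h=Nb,\qquad h^2=Nr.$$

On a curve $R$, the forms $\omega_k$ take values in the fixed space of $\sigma_R$. They also vanish on the curves contracted by $\tilde X\to X'$, which are rational. Hence $\Theta\cdot[P]=0$. Since $Q_{p,c}\le\mathrm{id}$, it follows that $\Theta\cdot\Phi\le\sum x_p\operatorname{tr}A_p$.

Now let $\lambda=\delta/(r+b)$ and $v=\Phi-\lambda(\Theta+h)$. The operator $v\cdot H$ is invariant and traceless, hence zero by Schur's lemma. By (2.3),
$$0\ge v^2\ge\Phi^2-\frac{N\delta^2}{r+b}+\sum_p\bigl(\lambda^2\|A_p\|^2-2\lambda x_p\operatorname{tr}A_p\bigr).$$
Each term of the last sum is at least $-x_p^2\operatorname{rk}A_p$. Thus
$$N\delta+\sum_p\bigl(2x_ps_p-s_p-x_p^2(r_p+b_p)\bigr)\le\frac{N\delta^2}{r+b}.\tag{2.5}$$

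Take $x_p=2$ for the tangent clusters and $x_p=1$ for the others. A tangent cluster contributes $2s(B')$ to the sum, and any other cluster contributes $s_p-r_p-b_p\ge0$. By the list at the end of 2.2, the sum is at least $N\delta^*$. ∎

## 3. Calculation of the overlaps

Define the *overlap* of a cluster $p$ as
$$t_p=\max\{\operatorname{rk}P_iP_j:\ i\ne j\in I_p\}.$$
Note that $\operatorname{rk}P_gP_h=\operatorname{rk}(g-1)(h-1)$, and that this number is symmetric in $g,h$. Therefore
$$s([\sigma_i,\sigma_j])=\operatorname{rk}(\sigma_i\sigma_j-\sigma_j\sigma_i)\le2t_p.\tag{3.1}$$

**Theorem 3.1.** *One has $\sum_pt_p\le80N(\delta+\delta^*)$.*

This theorem is proved in 3.3.

### 3.1. A trace inequality

For a unitary operator $g$ with eigenvalues $\exp(2\pi\sqrt{-1}\,\alpha)$, $0\le\alpha<1$, put
$$\varphi(g)=\sum\alpha(1-\alpha).$$

We use Rotfel'd's inequality, see [U]: if $F\colon[0,\infty)\to[0,\infty)$ is concave and $F(0)=0$, then
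$$\operatorname{tr}F(|A+A'|)\le\operatorname{tr}F(|A|)+\operatorname{tr}F(|A'|)$$
for all square matrices $A,A'$.

**Lemma 3.2.** *For any unitary operators $g,h$, one has*
$$\varphi(g)+\varphi(h)-\varphi(gh)\ge\frac1{8\pi^2}\|(g-1)(h-1)\|^2.$$

*Proof.* One has $\varphi(g)=\operatorname{tr}F(|g-1|)$, where $F(2\sin\pi\alpha)=\alpha(1-\alpha)$ for $0\le\alpha\le\frac12$. With $u=\pi(\frac12-\alpha)$, the derivative is $F'=u/(\pi^2\sin u)$. Hence $F(x)-x/\pi^2$ is concave and nondecreasing on $[0,2]$. Extend this function by a constant.

Put $A=g-1$ and $A'=h^{-1}-1$. The operator $A-A'$ has the same singular values as $gh-1$. By Rotfel'd's inequality,
$$\pi^2\bigl(\varphi(g)+\varphi(h)-\varphi(gh)\bigr)\ge\Delta:=\operatorname{tr}|A|+\operatorname{tr}|A'|-\operatorname{tr}|A-A'|.$$

Take polar decompositions $A=U|A|$, $A'=U'|A'|$, and $A-A'=T|A-A'|$, where $U,U',T$ are unitary and $U,U'$ are functions of $g,h$, respectively. Then
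$$2\Delta=\bigl\||A|^{1/2}(U-T)\bigr\|^2+\bigl\|(T+U')|A'|^{1/2}\bigr\|^2.$$
Since $|A|,|A'|\le2$, the operator $Y=|A|^{1/2}(U+U')|A'|^{1/2}$ satisfies $\|Y\|^2\le8\Delta$.

Write $Y$ in orthonormal eigenbases of $g$ and $h$. If $a,a'>0$ are eigenvalues of $|A|,|A'|$, the corresponding eigenvalues of $U,U'$ have real parts $-a/2$ and $-a'/2$. Their sum therefore has modulus at least $\sqrt{aa'}$. Comparing entries, we get $\|Y\|\ge\|AA'\|=\|(g-1)(h-1)\|$. ∎

### 3.2. The Hodge bundle

For a cluster $p$, put $\varphi_p=\sum_{i\in I_p}\varphi(\sigma_i)-\varphi(g_p)$.

**Lemma 3.3.** *One has $\sum_p\varphi_p\le N(\delta/4+\delta^*)$.*

*Proof.* Let $f\colon Z\to T$ be a smooth equivariant model of the covering, fibered over $T=\mathbb P^1$ or $\Gamma$, and let $F$ be a generic fiber. Consider the vector bundle and the virtual module
$$\mathcal E_T=\bigl(f_*\omega_{Z/T}\otimes(V\oplus\bar V)\bigr)^G,\qquad
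\Lambda=\chi(\mathcal O_Z)-\chi(\mathcal O_T)\chi(\mathcal O_F).$$
The rank of $\mathcal E_T$ is $\langle H^1(F)\rangle=\delta-2r$. The group $G$ acts trivially on $R^1f_*\omega_Z=\omega_T$. Hence duality and Riemann–Roch give $\deg\mathcal E_T=\langle\Lambda+\Lambda^\vee\rangle$.

By the base change inclusion for $f_*\omega_{Z/T}$, see [V], the bundle $\mathcal E_\Gamma$ is a subsheaf of full rank in the pull-back of $\mathcal E_{\mathbb P^1}$. Hence $\deg\mathcal E_\Gamma\le N\deg\mathcal E_{\mathbb P^1}$.

Since $\varphi(\sigma_i)\le s_i/4$, it suffices to show that $\deg\mathcal E_{\mathbb P^1}\le\delta^*$ and
$$\deg\mathcal E_\Gamma=\sum_p\varphi_p-N\sum_{i=1}^d\varphi(\sigma_i).\tag{3.2}$$

*The degree over $\mathbb P^1$.* Denote by $e$ the topological Euler characteristic, regarded as a virtual module where appropriate. The projection from $O$ shows that
$$e(B'\smallsetminus\operatorname{Sing}B)=2\deg B'-d^*(B')-\sum_z\operatorname{mult}_zB'.$$
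Stratifying the plane, we obtain
$$\langle e(X_0)\rangle=3r-2\delta+\sum_{B'}s(B')d^*(B')+\sum_z(s_z-r_z).$$
Hence
$$\langle H^2(X)\rangle-2b=\langle e(X)\rangle=3r-2\delta+\delta^*+\sum_z\langle H^2(X_z)\rangle.$$
The exceptional curves are independent classes of type $(1,1)$. Therefore
$$\langle H^{2,0}\oplus H^{0,2}\rangle\le3r-2\delta+\delta^*+2b.$$
Thus
$$\deg\mathcal E_{\mathbb P^1}=\langle H^{2,0}\oplus H^{0,2}\rangle-b+(\delta-2r)\le\delta^*+(r+b-\delta)\le\delta^*,$$
the last step by Theorem 2.1.

*The degree over $\Gamma$.* The clusters lying over one point of $\Gamma$ and having the same set $I_p$ form a chain. By the choice of $\Gamma$, its length $\ell$ is divisible by $|G|$.

Each blow-up in the chain multiplies the meridian of the fiber component by $g_p$. By induction, the covering is unramified along the last exceptional curve of each chain. Contract the other $\ell-1$ curves, which are $(-2)$-curves, to a point $uv=t^\ell$.

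Let $o$ be the order of $g_p$, and put $\zeta=\exp(2\pi\sqrt{-1}/o)$. Over the contracted point, the normalized covering has $|G|/o$ points of the form $xy=t^{\ell/o}$. A conjugate of $g_p$ acts on $(x,y,t)$ with eigenvalues $(\zeta,\zeta^{-1},1)$.

Take for $Z$ the minimal resolution of this covering. The points of $Z$ with nontrivial stabilizers are among the following:

- $|G|\ell/o^2$ nodes of fibers for each chain, with eigenvalues $(\zeta,\zeta^{-1})$;
- the smooth curves over the $\tilde B_i$, which are étale over $\Gamma$.

If $\sigma_i$ has order $o_i$, the usual self-intersections of the reduced curves over $\tilde B_i$ add up to $|G|\tilde B_i^2/o_i^2$.

Apply the holomorphic Lefschetz formula [AS] to $Z$ and to $F$. The terms involving the genera of the fixed curves cancel in $\Lambda$. Thus, for $g\ne1$,
$$\operatorname{tr}(g|\Lambda)=\sum_{\text{fixed curves }R}\frac{R^2}{|1-\zeta_R|^2}+\sum_{\text{fixed nodes }q}\frac1{|1-\zeta_q|^2},$$
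where $R^2$ is the usual self-intersection of the reduced curve, and $\zeta_R,\zeta_q$ are normal eigenvalues of $g$.

Since $Z/G$ is birationally ruled over $\Gamma$, the trivial representation has multiplicity zero in $\Lambda$. Therefore
$$\deg\mathcal E_\Gamma=-\frac1{|G|}\sum_{g\ne1}\operatorname{tr}(g|\Lambda)\,\|g-1\|^2.$$

For $0\le k<o$, Parseval's identity gives
$$\sum_{j=1}^{o-1}\frac{|1-\zeta^{jk}|^2}{|1-\zeta^j|^2}=k(o-k).$$
So a section contributes $-\varphi(\sigma_i)\tilde B_i^2$ to the degree, and a chain contributes $-\ell\varphi(g_p)$. In view of (2.2), this is (3.2). ∎

### 3.3. Proof of Theorem 3.1

Lemma 3.3 applies to every Galois conjugate of $V$, with the same $\delta$, $\delta^*$, and $t_p$. Since $8\pi^2<80$, it suffices to show that the mean of $\varphi_p$ over these conjugates is at least $t_p/8\pi^2$.

Number the generators so that $g_p=\sigma_1\cdots\sigma_k$. Put
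$$h_j=\sigma_1\cdots\sigma_j,\qquad Y_j=(h_{j-1}-1)(\sigma_j-1),\qquad\rho_j=\operatorname{rk}Y_j.$$
By Lemma 3.2, one has $8\pi^2\varphi_p\ge\sum_j\|Y_j\|^2$.

The operator $Y_jY_j^*$ comes from $\mathbb Z[G]$. The product of its nonzero eigenvalues is a coefficient of its characteristic polynomial, hence a nonzero algebraic integer. The conjugates of this integer are the analogous products for the conjugates of $V$. By the inequality of arithmetic and geometric means, the mean of $\|Y_j\|^2$ is at least $\rho_j$.

It remains to show that $t_p\le\sum\rho_j$. For any $g,h$, the map $h-1$ takes $\ker(gh-1)$ to $M_g\cap M_h$, and its kernel there is the common fixed space of $g$ and $h$. Hence the codimension of $M_{gh}$ in $M_g+M_h$ is at most $\dim(M_g\cap M_h)\le\operatorname{rk}P_gP_h$.

By induction, $M_{h_{j-1}}$ has codimension at most $\sum_{i<j}\rho_i$ in $\sum_{i<j}M_{\sigma_i}$. Therefore $\operatorname{rk}P_iP_j\le\rho_1+\dots+\rho_j$ for $i<j$. ∎

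## 4. The lower bound

In this section we assume that $B$ is irreducible or $V$ is primitive. In both cases, *$V$ is isotypic for the normal subgroup generated by any meridian*. In the first case this subgroup is $G$, and in the second case the assertion is Clifford's theorem.

Call a cluster $p$ *abelian* if the $\sigma_i$, $i\in I_p$, commute as operators on $V$. Put
$$o_i=\frac1{s_i}\sum_{\substack{p\text{ abelian}\\ I_p\ni i}}\ \sum_{j\in I_p\smallsetminus i}\operatorname{tr}P_iP_j,\qquad
w_i=N+12o_i+\sum_{\substack{p\text{ non-abelian}\\ I_p\ni i}}(|I_p|-1),$$
and let $W=\sum_iw_i$.

**Theorem 4.1.** *One has $N\delta^2\le7r^2W$.*

### 4.1. A spectral gap

Let $\Omega$ be one of the classes $\Omega_i$, and let $s=s_i$. By Schur's lemma, $\mathbf EP=(s/r)\,\mathrm{id}$.

**Lemma 4.2.** *For any real function $u$ on $\Omega$ with $\mathbf Eu=0$ and any $K\in\operatorname{Herm}V$, one has*
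$$\mathbf E\|P(u-K)\|^2\ge\frac s3\,\mathbf Eu^2.$$

*Proof.* The operator $K\mapsto(r/s^2)\,\mathbf E[\operatorname{tr}(KP)P]$ on $\operatorname{Herm}V$ is equivariant and positive semidefinite. It fixes $\mathrm{id}$ and has trace $r/s$. Let $\theta$ be its largest eigenvalue on traceless operators, with $\theta=0$ if $r=1$. We claim that $\theta\le2/3$.

Assume that $\theta>0$, and let $L$ be an irreducible real $G$-submodule of the traceless $\theta$-eigenspace. Then $\theta\dim L\le r/s$.

The elements $\sigma\in\Omega$ act on $L$ nontrivially. Indeed, $V=V_1\otimes V_2$, where the subgroup generated by $\Omega$ acts irreducibly on $V_1$ and trivially on $V_2$. A traceless operator commuting with this subgroup has the form $K=\mathrm{id}\otimes K_2$. Then $\operatorname{tr}KP=0$ identically, contrary to $\theta>0$.

Let $L^\sigma$ be the fixed space of $\sigma$ in $L$. The mean of the projectors of $L$ to $(L^\sigma)^\perp$ is self-adjoint and equivariant, hence a scalar, and this scalar is at least $1/\dim L$. So, for $K\in L$,
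$$\mathbf E\operatorname{dist}(K,L^\sigma)^2\ge\frac{\theta s}r\|K\|^2.$$

On the other hand, the operator $K'=s^{-1}\operatorname{tr}(KP)P+(1-P)K(1-P)$ commutes with $\sigma$. Since $L$ is $\sigma$-invariant,
$$\operatorname{dist}(K,L^\sigma)^2\le\|K-K'\|^2\le2\bigl(\|KP\|^2-s^{-1}(\operatorname{tr}KP)^2\bigr).$$
The mean of the right-hand side is $2(1-\theta)(s/r)\|K\|^2$. Thus $\theta\le2(1-\theta)$, as claimed.

Now let $K$ be arbitrary. Since $\mathbf Eu=0$, its scalar part does not contribute to $\mathbf E[u\operatorname{tr}KP]$. Therefore
$$\mathbf E\|P(u-K)\|^2\ge s\,\mathbf Eu^2-2s\sqrt{\theta\,\mathbf Eu^2/r}\,\|K\|+\frac sr\|K\|^2\ge s(1-\theta)\,\mathbf Eu^2.\qquad∎$$

### 4.2. Proof of Theorem 4.1

If $p$ is abelian, then $G_p$ centralizes the operators $\sigma_i$, $i\in I_p$. Hence, for $f$ as in 2.3, the vector $f_{p,c}=\sum_{i\in I_p}f_i(g\sigma_ig^{-1})$ depends only on the coset $c=gG_p$.

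Apply (2.3) to the class $[f]+\sum_{p\text{ abelian}}\sum_ce_{p,c}\otimes f_{p,c}$. By (2.4), the quadratic form
$$\beta(f)=N\Bigl|\sum_i\mathbf Ef_i\Bigr|^2+\sum_i(\nu_i-N)\,\mathbf E|f_i|^2
-\sum_{p\text{ abelian}}\ \sum_{i\ne j\in I_p}\mathbf E_{g\in G}\bigl(f_i(g\sigma_ig^{-1}),f_j(g\sigma_jg^{-1})\bigr)$$
is positive semidefinite. Here $\nu_i\le w_i$ is the number of non-abelian clusters containing $i$, and the pairs $(i,j)$ are ordered. The form $\beta$ is $G$-invariant.

We estimate $\beta(f)$ from both sides for $f_i=P-(s_i/r)\,\mathrm{id}$.

*The estimate from below.* For the constant functions $s=(s_i)$, formula (2.2) gives $\beta(s)=\sum_{p\text{ non-abelian}}s_p^2$. Hence
$$\beta(f)=\beta(P)-\frac{\beta(s)}r=\frac{N\delta^2}r-N\delta-\sum_is_io_i-\sum_{p\text{ non-abelian}}s_p\Bigl(\frac{s_p}r-1\Bigr).$$
Since $s_i\le r$, we obtain
$$\beta(f)\ge N\delta^2/r-rW.\tag{4.1}$$

*The estimate from above.* Let $f^\mu$ be the coordinates of $f$ in an orthonormal basis of $\operatorname{Herm}V$. Define real functions $u_i^\mu$ by the condition
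$$\beta(f^\mu,f')=\sum_i\mathbf E(u_i^\mu f'_i)\quad\text{for all real }f'.$$
The function $f$ is equivariant and $\mathbf Ef_i=0$. As $\beta$ is invariant, the same holds for $u=(u^\mu)$. In particular, $c_i^2=\sum_\mu(u_i^\mu)^2$ is constant on $\Omega_i$. Put
$$J=\sum_i\frac{s_ic_i^2}{w_i},\qquad J_0=\sum_i\frac{s_i}{w_i},\qquad
K^\mu=\frac r{J_0}\sum_i\frac{\mathbf E(u_i^\mu P)}{w_i},\qquad
\xi_i^\mu=\frac{P(u_i^\mu-K^\mu)}{w_i}.$$
Then $\sum_i\mathbf E\xi_i^\mu=0$. By equivariance, $\sum_\mu(K^\mu)^2=\kappa^2\,\mathrm{id}$ for some $\kappa\ge0$.

Let $\Xi=\sum_iw_i\mathbf E|\xi_i|^2$. Expanding the square gives $\Xi=J-J_0\kappa^2$, whence $J_0\kappa^2\le J$. Lemma 4.2 gives $\Xi\ge J/3$.

We claim that $\beta(\xi)\le2\Xi$. The first term of $\beta(\xi)$ vanishes, and the second is at most $\Xi$. For the third term, note that
$$\sum_\mu\xi_i^\mu(\xi_i^\mu)^*\le\gamma_iP,\qquad\text{where }\gamma_i=2(c_i^2+\kappa^2)/w_i^2.$$
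If $P_i$ and $P_j$ commute, then $Q=P_iP_j$ is a projector and $(\xi_i,\xi_j)=(Q\xi_i,Q\xi_j)$. The modulus of this product is at most $\frac12(\gamma_i+\gamma_j)\operatorname{tr}Q$. The same holds after conjugation by any $g\in G$. So the third term is at most
$$\sum_i\gamma_is_io_i\le\frac1{12}\sum_i\gamma_is_iw_i=\frac{J+J_0\kappa^2}6\le\frac J3\le\Xi.$$
This proves the claim.

Consider the operator-valued function $\hat f=(f^\mu\,\mathrm{id})$. One has $\beta(\hat f)=r\beta(f)$. Using $\sum_i\mathbf E\xi_i^\mu=0$, we get
$$\beta(\hat f,\xi)=\sum_{i,\mu}\mathbf E(u_i^\mu\operatorname{tr}\xi_i^\mu)=\sum_{i,\mu}\mathbf E\operatorname{tr}\bigl((u_i^\mu-K^\mu)\xi_i^\mu\bigr)=\Xi.$$
The Cauchy–Schwarz inequality for $\beta$ gives $\Xi^2\le2r\beta(f)\,\Xi$. Hence $J\le6r\beta(f)$.

Finally, $|f_i|^2\le s_i$, so that
$$\beta(f)=\sum_i\mathbf E(u_i,f_i)\le\sum_ic_i\sqrt{s_i}\le\sqrt{JW}.$$
Thus $\beta(f)\le6rW$. Together with (4.1), this proves the theorem. ∎

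## 5. Proof of the principal results

### 5.1. Proof of Theorem 1.2

A non-abelian cluster has $t_p\ge1$ by (3.1), and in any cluster $\operatorname{tr}P_iP_j\le t_p$. By Theorem 3.1,
$$W\le Nd+12m(m-1)\sum_pt_p\le960m^2N(\delta+\delta^*).$$
Theorems 2.1 and 4.1 now give
$$r+b\le\frac{\delta^2}{\delta+\delta^*}\le6720\,m^2r^2.\qquad∎$$

### 5.2. Arbitrary subgroups

Let $B$ be irreducible, and let $G$ be the image of $\Pi$ in the permutation group of $\Pi/\Pi'$. Decompose $\mathbb C[\Pi/\Pi']=\mathbb C\oplus\bigoplus_kV_k$ into irreducible summands, so that $\sum r(V_k)=n-1$. A resolution $Y$ of the multiple plane has $b_1(Y)=\sum b(V_k)$.

By the Gysin sequence, $b_1(\Pi')-b_1(Y)$ is the dimension of the space of relations in $H^2(Y)$ between the components of the preimage of $B$. At most $n$ of these components are not exceptional. The exceptional components and the pull-back of $B$ are independent. So the difference is at most $n-1$, and
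$$b_1(\Pi')\le\sum_k\bigl(r(V_k)+b(V_k)\bigr).\tag{5.1}$$
Since $\sum r(V_k)^2\le(n-1)^2$, statement (1) of Theorem 1.1 follows from Theorem 1.2. ∎

### 5.3. Normal subgroups

Below, $C$ denotes various absolute constants. For an irreducible representation $V$ and $g\in G$, put $\lambda_V(g)=r/s(g)$ if $g$ acts nontrivially, and $\lambda_V(g)=0$ otherwise.

**Lemma 5.1.** *For any finite group $G$ and any $g\in G$, one has*
$$\sum_Vr(V)^2\lambda_V(g)^3\le C|G|.$$

*Proof.* For an integer $j\ge1$, let $\mathcal V_j$ be the set of all $V$ with $\lambda_V(g)\ge4j$. It suffices to show that $\sum_{V\in\mathcal V_j}r(V)^2\le2^{2-j}|G|$.

Pick $V_0\in\mathcal V_j$. It is spanned by the spaces moved by the conjugates of $g$. Hence there are conjugates $g_1,\dots,g_j$ such that no $M_{g_i}$ lies in the sum of the previous ones. Then $g_i\notin\langle g_1,\dots,g_{i-1}\rangle$, and so the $2^j$ ordered subproducts of $g_1\cdots g_j$ are distinct.

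In any $V\in\mathcal V_j$, each subproduct moves a space of dimension at most $r(V)/4$. The real part of its trace is therefore at least $r(V)/2$.

Let $x\in\mathbb Z[G]$ be the sum of the subproducts. By Plancherel's formula,
$$2^j|G|=\sum_Vr(V)\|x\|_V^2\ge\sum_V|\operatorname{tr}_Vx|^2\ge4^{j-1}\sum_{V\in\mathcal V_j}r(V)^2.\qquad∎$$

Now let $B$ be irreducible and $G=\Pi/\Pi'$. The clusters and the elements $\sigma_i\in G$ do not depend on $V$. By (2.2), there are $Nd(d-1)$ triples $(p,i,j)$ with $i\ne j\in I_p$. Each triple defines a commutator $c=[\sigma_i,\sigma_j]\in G$.

Fix a nontrivial irreducible $V$ and a meridian $\sigma$. Put $s=s(\sigma)$, so that $\delta=sd$. Let $\mathcal A$ be the set of triples whose commutator acts on $V$ nontrivially. As in 5.1,
$$W\le m^2|\mathcal A|+960m^2N(\delta+\delta^*)/s.$$
By Theorem 4.1, one of the two summands is at least $N\delta^2/14r^2$.

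If it is the second summand, Theorem 2.1 gives $r+b\le Cm^2r\lambda_V(\sigma)$.

Suppose that it is the first summand. By (3.1) and Theorem 3.1,
$$\sum_{\mathcal A}s(c)\le160m^2N(\delta+\delta^*).$$
Combine this with Theorem 2.1 and the inequality $|\mathcal A|^2\le\sum_{\mathcal A}s(c)\cdot\sum_{\mathcal A}1/s(c)$. We get
$$r+b\le\frac{160m^2N\delta^2}{|\mathcal A|^2}\sum_{\mathcal A}\frac1{s(c)}
\le\frac{Cm^6r^4}{Nd^2s^2}\sum_{\mathcal A}\frac1{s(c)}.$$

Since $s(c)\le2s$, in both cases we have
$$r+b\le Cm^6r\Bigl(\lambda_V(\sigma)^3+\frac1{Nd^2}\sum_{(p,i,j)}\lambda_V(c)^3\Bigr).$$
Multiply by $r$ and sum over all nontrivial $V$. By (5.1), the left-hand side is at least $b_1(\Pi')$. By Lemma 5.1, the right-hand side is at most $Cm^6|G|$. This proves statement (2) of Theorem 1.1. ∎

## 6. The examples

The first two examples establish the last assertion of Theorem 1.1.

### 6.1. Quadratic growth

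Let $A$ be a generic plane curve of degree $n\ge3$, and let $B$ be its dual. It is irreducible and has nodes and cusps only. The incidence surface
$$Y=\{(x,\ell):x\in A\cap\ell\}$$
is an $n$-fold covering of the dual plane branched along $B$. It is also a $\mathbb P^1$-bundle over $A$. Hence $b_1(\Pi')\ge b_1(Y)=(n-1)(n-2)$.

For the standard representation of the symmetric group one has $\delta=n(n-1)$, $\delta^*=n$, and $r+b=(n-1)^2=r^2$. Thus Theorem 2.1 becomes an equality, and the exponent of $r$ in Theorem 1.2 is also optimal.

### 6.2. Linear growth

The group of Zariski's sextic with six cusps on a conic is $\mathbb Z_2*\mathbb Z_3$, see [Z1]. It has torsion-free normal subgroups of arbitrarily large index $n$. Such a subgroup is free of rank $1+n/6$.

### 6.3. Digression: reducible curves

Let $A$ be a hyperelliptic curve of genus $g$. The map $A\times A\to\operatorname{Sym}^2\mathbb P^1=\mathbb P^2$ is a Galois covering with dihedral group of order $8$. It is branched along a conic and $2g+2$ of its tangents, so all singularities of the branch curve are of type $\mathbf A_1$ or $\mathbf A_3$.

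The imprimitive two-dimensional representation occurs in $H^1(A\times A)$ with multiplicity $2g$. Hence irreducibility cannot be dropped from Theorem 1.1, and the two alternative hypotheses of Theorem 1.2 cannot both be dropped.
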